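# Maxwell molecules under arbitrary deformation: self-similar asymptotics and a phase transition at large shear

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the long-time behaviour of all finite-energy solutions of the homoenergetic Boltzmann equation $\partial_tf=\operatorname{div}(Avf)+Q(f,f)$ for Maxwell molecules, with or without angular cutoff, for every matrix $A$. Earlier results require $A$ to be small. Every non-Dirac solution converges, after rescaling, to a universal self-similar profile. There are three regimes. In two of them the profile has infinite energy and the exponential scale acquires a power-law correction. In particular, strong uniform shear flow has no nontrivial self-similar solution of finite energy, and typical velocities grow exponentially more slowly than the thermal speed.

## 1. The problem and the results

Let $A$ be a real $3\times3$ matrix. We study probability measures $f_t$ on $\mathbb R^3$ solving
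$$\partial_tf=\operatorname{div}_v(Avf)+Q(f,f),\tag{1}$$
$$\langle Q(f,f),\psi\rangle=\tfrac12\iiint b(\cos\theta)\,[\psi(v')+\psi(v_*')-\psi(v)-\psi(v_*)]\,d\sigma\,f(dv)f(dv_*).$$
Here $v',v_*'=\frac12(v+v_*\pm|v-v_*|\sigma)$, and $\theta$ is the angle between $\sigma\in S^2$ and $v-v_*$. Uniform shear flow is the case $Av=Kv_2e_1$. The kernel $b\ge0$ is of one of two types.

* **Cutoff:** $b$ is integrable, and is bounded below by a positive constant on some interval. We then put $s=0$.
* **Non-cutoff:** $b$ is locally bounded on $[-1,1)$, and $\theta^{2+2s}b(\cos\theta)$ has a finite positive limit as $\theta\to0$, where $0<s<1$. True Maxwell molecules have $s=1/4$. In singular integrals the azimuth is integrated first.

Each initial law of finite energy has a unique finite-energy solution ([JNV], [BNV, §4], [K, Prop. 2.1]).

### Previous results

Equation (1) goes back to Truesdell [T] and Galkin [G], who solved its second-moment equations. With cutoff and **small** $A$, James, Nota and Velázquez [JNV] constructed finite-energy self-similar solutions. Bobylev, Nota and Velázquez [BNV] proved that these are unique and attract all data with a moment of order greater than 2. Duan and Liu [DL] proved smoothness of the profile for small shear; see also [DLS]. Kepka [K] treated non-cutoff kernels for small $A$, and recorded that the behaviour for large $A$ "remains open" [K, Remark 1.6].

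At large shear, moment computations show that higher moments of the temperature-rescaled distribution diverge, but do not decide whether that distribution has a nontrivial limit [MSG]. The recent strong-shear analysis [NV] is formal.

### New results

For $k\ne0$ put $\hat k=k/|k|$ and $k^\pm=\frac12(k\pm|k|\sigma)$. With $B=-A^{\mathsf T}$, define
$$\mathcal Lg(k)=Bk\cdot\nabla g(k)+\int_{S^2} b(\hat k\cdot\sigma)\,[g(k^+)+g(k^-)-g(k)]\,d\sigma.\tag{2}$$
We show in §3 that for $p>2s$ this operator has a positive eigenfunction $h_p$, homogeneous of degree $p$. Its eigenvalue $\lambda(p)$ is analytic and strictly convex, and $\lambda(p)/p\to\infty$ as $p\downarrow2s$. Let $\alpha$ be the unique minimiser of $\lambda(p)/p$ on $(2s,2]$, put $\beta=\lambda(\alpha)/\alpha$, and define $\kappa$ by the table.

| Case | $2\lambda'(2)-\lambda(2)$ | $\alpha$ | $\kappa$ |
|---|---|---|---|
| I | $<0$ | $2$ | $0$ |
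| II | $=0$ | $2$ | $1/2$ |
| III | $>0$ | $<2$ | $3/2$ |

**Theorem 1.** For every $A$ there is an even, atomless probability measure $F$ with the following properties.

1. Let $f_0$ have finite energy and mean $u_0$, and not be a Dirac mass. There is $a>0$ such that, if $V_t$ has law $f_t$, then
$$\frac{V_t-e^{-tA}u_0}{a\,t^{-\kappa/\alpha}\,e^{\beta t}}\longrightarrow F\quad\text{in law as }t\to\infty.$$
2. $F$ is a self-similar profile: $\operatorname{div}((A+\beta I)vF)+Q(F,F)=0$ against test functions in $C_c^2$.
3. As $k\to0$, $1-\hat F(k)\sim h_2(k)$ in Case I, and $1-\hat F(k)\sim h_\alpha(k)\log(1/|k|)$ in Cases II and III. In Case I, $F$ has finite energy. Otherwise its moment of order $q>0$ is finite exactly when $q<\alpha$.
4. A non-Dirac finite-energy solution of the form $f_t=\operatorname{Law}(e^{\beta't}V)$ exists only in Case I. Then $\beta'=\beta$, and the law of $V-\mathbb EV$ is a dilate of $F$.

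The variance of $f_t$ always grows like $e^{\lambda(2)t}$. So in Cases II and III the centred solution, rescaled by its thermal speed, converges to $\delta_0$.

**Theorem 2.** Let $Av=Kv_2e_1$ with $K>0$, and let $\varrho=\frac34\int b\sin^2\theta\,d\sigma$.

1. $\lambda(2)\sim(\frac23\varrho K^2)^{1/3}$ as $K\to\infty$, whereas $\beta\le C_pK^{p/(p+1)}$ for all $K\ge1$ and $p\in(2s,2)$. Case I holds for small $K$, Case III for all large $K$, and Case II for some $K$.
2. In the cutoff case, with $\int b\,d\sigma=1$, let $y_*=0.768\ldots$ be the positive root of $2(1-y)e^y=1$. Then, as $K\to\infty$,
$$\alpha\sim \frac{y_*}{\log K},\qquad \beta\sim2e^{y_*}\log K=(4.311\ldots)\log K.$$

We do not claim that the critical value of $K$ is unique. The constant $4.311\ldots$ is Devroye's constant for the height of binary search trees [D].

### Method

We use the idea of Ossiander's representation of Navier–Stokes solutions [O], which builds on Le Jan and Sznitman [LS]. The solution is an expectation over a tree-indexed Markov process, and dividing by a majorizing kernel $h$ turns the linear part of the equation into an $h$-transformed Markov evolution. The arguments in [BNV, K] use the majorant $|k|^p$, and need $A$ small. We use the exact kernel $h_\alpha$. In Cases II and III the transformed process has no radial drift, and the nonlinearity acts on it as an absorbing wall.

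Tree expansions for Maxwell molecules are due to Wild and McKean [M], and the function $\lambda(p)/p$ appears for isotropic models in [BCG]. The exponents $1/2$ and $3/2$ are Bramson's [Br]. They were obtained for one-dimensional kinetic models with independent scalar weights in [BBM, BKM]. Those results do not apply here, since our weights depend on a direction that evolves along the tree. Our comparison with a Dirichlet heat equation is inspired by [NRR].

## 2. The branching process

Translating $f_t$ by $-e^{-tA}u_0$, we assume that it is centred. Replacing $b(\cos\theta)$ by $[b(\cos\theta)+b(-\cos\theta)]1_{\theta\le\pi/2}$ does not change (1) or (2), so we assume $\theta\le\pi/2$. Fix a nondegenerate compact interval $I_0\subset(0,\pi/2)$ of angles on which $b$ is bounded below by a positive constant.

The Fourier transform $\varphi_t=\hat f_t$ is $C^1$ in $t$ and $C^2$ in $k$, and $|1-\varphi_t(k)|\le C|k|^2$ locally uniformly in $t$. Bobylev's formula (see [BNV, K]) gives
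$$\partial_t\varphi=Bk\cdot\nabla\varphi+\int b\,[\varphi(k^+)\varphi(k^-)-\varphi(k)]\,d\sigma.\tag{3}$$
Note that $k^++k^-=k$, $|k^+|=|k|\cos\frac\theta2$ and $|k^-|=|k|\sin\frac\theta2$.

**One particle.** We construct a process $\xi_t$ that follows $\dot k=Bk$ and jumps from $k$ to $k^+$ with intensity $b\,d\sigma$.

Fix a unit vector $e$. Let $g_\sigma$ be $\cos\frac\theta2$ times the rotation by $\theta/2$ from $e$ towards $\sigma$, so that $g_\sigma e=(e+\sigma)/2$. Take a Poisson process of intensity $dt\,b(e\cdot\sigma)d\sigma$. Let $Z_t$ be the product of the $g_\sigma$ up to time $t$, with later factors on the right. This is a well-defined Lévy process in $\mathbb R_+\times O(3)$, because $g_\sigma-I=O(\theta)$ and its azimuthal mean is $O(\theta^2)$. Choose $N_0\in\mathbb R_+\times O(3)$ with $N_0e=k$, and solve the pathwise ODE
$$\xi_t=N_tZ_te,\qquad \dot N_t=\Omega(\hat\xi_t)N_t,\qquad \Omega(\omega)=(\omega\cdot B\omega)I+(B\omega)\omega^{\mathsf T}-\omega(B\omega)^{\mathsf T}.$$
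Since $\Omega(\omega)\omega=B\omega$, the process $\xi$ has the required dynamics.

The law of $Z$ is invariant under conjugation by orthogonal maps fixing $e$. So the law of $\xi$ depends only on $k$, and $\xi$ is Markov. Its paths depend continuously on $(N_0,B)$. Multiplying $k$ by a nonzero real number multiplies $\xi$ by that number. Let $T_t$ be the semigroup of $\xi$.

**The tree.** At each jump from $k$ to $k^+$, a child is born at $k^-$. Children move and reproduce independently by the same rule, as in Bertoin's cell systems [Be]. Let $(k_j(t))_j$ be the countable family of all particles at time $t$, and set
$$S_tg(k)=\mathbb E_k\sum_jg(k_j(t)),\qquad Jg(k)=\int b\,g(k^-)\,d\sigma.$$
By the compensation formula, the contributions of successive generations are $S^{(0)}_t=T_t$ and $S_t^{(n+1)}=\int_0^tT_rJS^{(n)}_{t-r}\,dr$.

Identify continuous $p$-homogeneous functions with $C(S^2)$. For $p>2s$, $J$ is bounded on this space, with norm $a_p=\int b\sin^p\frac\theta2\,d\sigma$. So $S_t$ is the strongly continuous semigroup obtained by perturbing $T_t$ by $J$. Its generator agrees with (2) on smooth functions, and eigenfunctions of $\mathcal L$ are understood as eigenfunctions of this generator.

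Let $\rho_j(t)$ be the particle lengths obtained from the same Poisson processes when $B=0$ and $|k|=1$. Then
$$e^{-\|B\|t}\le\frac{|k_j(t)|}{|k|\rho_j(t)}\le e^{\|B\|t},\qquad \mathbb E\sum_j\rho_j(t)^p=e^{\lambda_0(p)t},\tag{4}$$
where $\lambda_0(p)=\int b\,(\cos^p\frac\theta2+\sin^p\frac\theta2-1)\,d\sigma$.

**Lemma 1.** For $p>2s$ and $t\le1$, $\mathbb E_k(\sum_j|k_j(t)|^p)^2\le C|k|^{2p}$. Moreover, for all $t,r\ge0$,
$$\varphi_{t+r}(k)=\mathbb E_k\prod_j\varphi_t(k_j(r)).\tag{5}$$

*Proof.* Let $Y^n_t$ be the sum of $\rho_j(t)^p$ over generations at most $n$. Then $Y^{n+1}_t$ is at most $1$ plus a sum, over the Poisson points $(r,\sigma)$ with $r\le t$, of $\sin^p\frac\theta2$ times an independent copy of $Y^n_{t-r}$. The mean and variance formulas for Poisson sums give inductively $\mathbb EY_t^n\le e^{a_pt}$ and
$$\mathbb E(Y^{n+1}_t)^2\le e^{2a_pt}+a_p\int_0^t\mathbb E(Y_r^n)^2dr\le2e^{2a_pt}.$$
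With (4), this proves the first claim.

It suffices to prove (5) for $t=0$. For $u\le r$, let $\Pi_u$ be the product of $\varphi_{r-u'}(k^-)$ over the children of the first particle, born at times $u'\le u$ and positions $k^-$. This process has finite variation, since $|1-\varphi(k^-)|\le C\theta^2$. By Itô's formula and (3), $\Pi_u\varphi_{r-u}(\xi_u)$ is a bounded martingale. Hence $\varphi_r(k)=\mathbb E_k[\varphi_0(\xi_r)\Pi_r]$.

Apply this identity to each child, and iterate. We will repeatedly use
$$\Big|\prod z_j-\prod z_j'\Big|\le\sum|z_j-z_j'|\qquad(|z_j|,|z'_j|\le1).\tag{6}$$
By (6), dropping the factors of generation $n$ costs at most a constant times the expected sum of their squared lengths at birth. This is $O((a_2r)^n/n!)$, which tends to $0$. ∎

**Lemma 2.** There are $\varepsilon_0\in(0,1)$, $c>0$ and a ball $\mathcal B$ away from $0$ such that, for $|k|=1$, the law of $\xi_{\varepsilon_0}$ dominates $c$ times Lebesgue measure on $N_0\mathcal B$.

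*Proof.* Consider the map $(\sigma_1,\sigma_2)\mapsto g_{\sigma_1}g_{\sigma_2}e$, with both angles interior to $I_0$. It has rank 3 wherever $e$, $g_{\sigma_1}e$ and $g_{\sigma_1}g_{\sigma_2}e$ are not coplanar. Indeed, varying the azimuths rotates the image about $e$ and about $g_{\sigma_1}e$, while varying $\theta_2$ changes its length.

With positive probability, exactly two Poisson points in $[0,\varepsilon_0]$ have angles in $I_0$, and all partial products of the other factors stay close to the identity. Condition on everything except the marks $\sigma_1,\sigma_2$ of these two points. The joint density of the marks is bounded below. For small $\varepsilon_0$, $N_0^{-1}\xi_{\varepsilon_0}$ is uniformly $C^1$-close to the map above. The inverse function theorem gives the claim. ∎

## 3. Majorizing kernels

Let $\lambda(p)$ be the growth bound of $S_t$ on $p$-homogeneous functions. By (4), $|\lambda(p)-\lambda_0(p)|\le p\|B\|$. Therefore $\lambda(p)/p\to\infty$ as $p\downarrow2s$.

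We use the following Perron–Frobenius theorem [EN, §VI.3]. Let $S_t$ be a positive, irreducible, strongly continuous semigroup on $C(S^2)$ whose essential growth bound is less than its growth bound $\lambda$. Then $e^{-\lambda t}S_t$ converges in norm, exponentially fast, to a rank-one projection $h\otimes m$, where $h>0$ and $m$ is a positive measure of full support.

Our semigroup is irreducible. A jump turns $\hat\xi$ by $\theta/2$ along an arbitrary great circle, so finitely many jumps with $\theta\in I_0$, made in a short time, reach any open set of directions with positive probability.

To bound the essential growth, fix $\theta_0\ge0$ with $\mu_0=\int_{\theta>\theta_0}b\,d\sigma<\infty$. Let $T'_t$ be the semigroup of $\xi$ killed at its first jump with $\theta>\theta_0$. Then $S$ is the perturbation of $T'$ by
$$J'g=\int_{\theta>\theta_0}b\,g(k^+)\,d\sigma+Jg.$$
On $C(S^2)$, $J'$ is a rotation-invariant integral operator with an $L^1$ kernel. It is a norm limit of operators with continuous kernels, hence compact. So the essential growth bound of $S$ is at most the growth bound of $T'$. We check that the latter is less than $\lambda(p)$.

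* *Non-cutoff.* The growth bound of $T'$ is at most $p\|B\|-\mu_0$, and $\mu_0\to\infty$ as $\theta_0\to0$.
* *Cutoff.* Take $\theta_0=0$, so that $\|T_t'\|=e^{-\mu_0t}\|e^{tB}\|^p$. Since $k^++k^-=k$, we have $J'|v\cdot k|^p\ge c_p\mu_0|v\cdot k|^p$ for every $v$, where $c_p=\min(1,2^{1-p})$. The perturbation series then gives $\|S_t\|\ge e^{c_p\mu_0t}\|T'_t\|$.

We obtain a continuous $p$-homogeneous function $h_p\asymp|k|^p$ with $S_th_p=e^{\lambda(p)t}h_p$. The operator $S_1$, acting on degree $p$, is norm-analytic for $\operatorname{Re}p>2s$. Its dominant eigenvalue is simple and isolated for real $p$. So $\lambda(p)$ is analytic, and so is $h_p$ after a suitable normalisation.

Letting $|k|\to0$ in (5) shows that $\int(k\cdot v)^2f_t(dv)$ evolves by $S_t$. This gives the variance growth stated after Theorem 1.

### The transformed process

Write $k=e^{-x}\omega$ with $(x,\omega)\in\mathbb R\times S^2$, and define
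$$P_tg=e^{-\lambda(p)t}\,\frac{S_t(h_pg)}{h_p},\qquad P=P_1.$$
These are Markov kernels commuting with translations in $x$. By (4), an increment of $x$ over a time at most 1 is at least $-C_0$, where $C_0=1+\|B\|$, and has a uniformly bounded exponential moment.

The direction has an invariant law $\nu$ of full support, and $P_tq\to\nu(q)$ uniformly and exponentially fast for $q\in C(S^2)$. By uniqueness, $h_p$ and $\nu$ are even. We write
$$\bar g(x)=\int g(x,\omega)\,\nu(d\omega).$$

Let $\mathcal U$ denote convolution in $x$ with a smooth probability density $U$ of sufficiently small support. It commutes with every translation-invariant kernel. By Lemma 2 and $P=P_{\varepsilon_0}P_{1-\varepsilon_0}$,
$$P=\delta_0P'\mathcal U+(1-\delta_0)P''\tag{7}$$
for some $\delta_0\in(0,1)$ and translation-invariant Markov kernels $P',P''$.

For $\zeta\in\mathbb R$, define $\hat P_\zeta q=e^{-i\zeta x}P(e^{i\zeta x}q)$ on functions $q(\omega)$. By (7),
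$$\|\hat P_\zeta\|\le1-\delta_0+\delta_0|\hat U(\zeta)|\le e^{-c\min(1,\zeta^2)}.\tag{8}$$
This operator is conjugate to $e^{-\lambda(p)}S_1$ acting on degree $p-i\zeta$. For small $\zeta$, perturbation theory gives
$$\hat P_\zeta^{\,n}=e^{n(\lambda(p-i\zeta)-\lambda(p))}\big(\nu+O(|\zeta|)\big)+O(e^{-cn}).\tag{9}$$
The operator norms are total variation norms of kernels, so these estimates also hold on bounded Borel functions.

Comparing (8) and (9) gives $\lambda''(p)>0$. Thus $p\lambda'(p)-\lambda(p)$ is strictly increasing, which justifies the definition of $\alpha$ and the table in §1.

### The nonlinear equation

Rescaling velocities by $e^{-\beta t}$ replaces $A$ by $A+\beta I$ and $\lambda(p)$ by $\lambda(p)-\beta p$. **Until §8 we therefore assume $\beta=\lambda(\alpha)=0$, and take $p=\alpha$ and $h=h_\alpha$.** Put
$$\chi_t=\frac{1-\varphi_t}{h},\qquad \chi_t^*=\frac{1-|\varphi_t|}{h}.$$
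A prime on $\chi$ will denote a second solution. Clearly
$$|\chi_t|\le 2/h\le Ce^{\alpha x},\qquad|\chi_0|\le C\min(e^{\alpha x},e^{-(2-\alpha)x}).\tag{10}$$

**Lemma 3.** The functions $\chi_t$ are uniformly bounded, and
$$|\chi_{t+r}-\chi'_{t'+r}|\le P_r|\chi_t-\chi'_{t'}|\qquad(r\ge0),\tag{11}$$
$$|\chi_{t+r}-P_r\chi_t|\le C\min(1,e^{-\alpha x})\qquad(0\le r\le1),\tag{12}$$
$$\chi^*_{t+1}\ge Pg-C\|g\|_\infty^2e^{-\alpha x}\qquad\text{if }0\le g\le\chi_t^*.\tag{13}$$

*Proof.* Inequality (11) follows from (5) and (6). Taking the second solution to be $\varphi\equiv1$ gives $|\chi_{t+r}|\le P_r|\chi_t|$, hence boundedness. If $|1-u_j|\le1$ for all $j$, then
$$\Big|1-\prod(1-u_j)-\sum u_j\Big|\le\Big(\sum|u_j|\Big)^2.$$
For (12), apply this in (5) and use the second-moment bound of Lemma 1. For (13), apply it to $|\varphi_{t+1}(k)|\le\mathbb E_k\prod_j(1-hg)(k_j(1))$. ∎

Finally, $\varphi_t(\rho k)$ is again a solution for each $\rho>0$. This dilation replaces $\chi_t(x,\omega)$ by $\rho^\alpha\chi_t(x-\log\rho,\omega)$.

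## 4. Convergence in Case I

When $\alpha=2$, $\chi_0$ converges uniformly in $\omega$, as $x\to\infty$, to
$$q(\omega)=\frac1{2h(\omega)}\int(\omega\cdot v)^2f_0(dv),$$
and $\nu(q)>0$. In Case I we dilate so that $\nu(q)=1$.

Since $\lambda'(2)<0$, we can fix $\varepsilon\in(0,2)$ with $\lambda(2+\varepsilon)<0$. As $e^{-\varepsilon x}\asymp h_{2+\varepsilon}/h_2$, we have $P_te^{-\varepsilon x}\le Ce^{-ct}e^{-\varepsilon x}$. Telescoping (12) gives $|\chi_t-P_t\chi_0|\le Ce^{-\varepsilon x}$. For every $\eta>0$ we also have $|\chi_0-q|\le\eta+C_\eta e^{-\varepsilon x}$. Hence
$$|\chi_t-1|\le\eta+Ce^{-ct}+C_\eta e^{-\varepsilon x}.$$
For two normalised solutions and $t'\ge t$, apply (11) over a time $t/2$:
$$|\chi_t-\chi'_{t'}|\le2\eta+C_\eta e^{-ct/2}(1+e^{-\varepsilon x}).$$
So $\chi_t$ converges to a limit $\chi_\infty$ that is independent of the solution, and $\chi_\infty\to1$ as $x\to\infty$.

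## 5. Estimates for the driftless chain

In Cases II and III, $\lambda(\alpha)=\lambda'(\alpha)=0$. Put $D=\lambda''(\alpha)/2>0$. Let $X_n=(x_n,\omega_n)$ be the chain with kernel $P$, and let $\tau_a=\min\{n\ge0:x_n\le a\}$. All estimates are uniform in the starting direction. A quantity is *negligible* if it is $O(n^{-N})$ for every $N$.

On the sphere, write $h_{\alpha-z}/h_\alpha=\phi_z=1+z\psi_1+z^2\psi_2+\cdots$. Then
$$P(e^{zx}\phi_z)=e^{\lambda(\alpha-z)}e^{zx}\phi_z,\qquad\lambda(\alpha-z)=Dz^2+O(z^3).$$
The corresponding exponential martingales, for small real $z$, give
$$\mathbb P_x\Big(\max_{j\le n}|x_j-x|\ge r\Big)\le Ce^{-c\min(r,\,r^2/n)}.\tag{14}$$

For a function $W(x)$, put $\widetilde W=W+\psi_1W'+\psi_2W''$. Comparing coefficients of $1,z,z^2$ above gives $P\widetilde W=\widetilde W+DW''$ for polynomials of degree at most 2. Taylor's formula then gives, for general $W$,
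$$P\widetilde W=\widetilde W+DW''+O\Big(\sup_{x'\ge x-C_0}|W'''(x')|\Big).\tag{15}$$

Let $G_n$ be the centred Gaussian density of variance $2Dn$.

**Lemma 4.** Suppose $|g|\le1$ and $g$ is supported in $I\times S^2$, where $I$ is an interval of length $|I|\ge1$. Then $|P^ng-G_n*\bar g|\le C|I|/n$ for $n\ge1$.

*Proof.* We use Nagaev's spectral method [N]. Put $R_n=P^n-((1-\delta_0)P'')^n$, and define $\hat R_{n,\zeta}$ as we did $\hat P_\zeta$. The subtracted operator has exponentially small norm. Telescoping and (8) give
$$\|\hat R_{n,\zeta}\|\le n|\hat U(\zeta)|e^{-c(n-1)\min(1,\zeta^2)}.$$
For small $\zeta$, (9) gives
$$\|\hat R_{n,\zeta}-e^{-Dn\zeta^2}\nu\|\le C(|\zeta|+n|\zeta|^3)e^{-cn\zeta^2}+Ce^{-cn}.$$
Together these imply $\int_{\mathbb R}\|\hat R_{n,\zeta}-e^{-Dn\zeta^2}\nu\|\,d\zeta\le C/n$. Every term of $R_n$ contains the factor $\mathcal U$, so Fourier inversion in $x$ applies. The Fourier transform of $g$ in $x$ is bounded by $|I|$, and the claim follows. ∎

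### Barriers

For $0<\mu<2$, $\gamma>0$ and $\delta\ge0$, define on $x>0$
$$W_t(x)=t^{-\gamma}(\Psi(y)-\delta),\qquad y=\frac{x}{\sqrt{Dt}},\qquad\Psi(y)=(ye^{-y^2/4})^\mu.$$
Direct computation gives $t^{\gamma+1}(D\partial_x^2-\partial_t)W_t=\Psi H-\gamma\delta$, where
$$H(y)=\gamma-\mu+\mu(\mu-1)(1/y-y/2)^2.$$
We have $|\Psi^{(i)}|\le C\Psi\cdot(y^{-1}+y)^i$ for $i\le 3$, and $\Psi\cdot(y^{-3}+y^3)$ is comparable to a decreasing function. So (15) and Taylor's formula in $t$ give, for large $t$ and $2C_0\le x\le t^{2/3}$,
$$t^{\gamma+1}\big(P\widetilde W_t-\widetilde W_{t+1}\big)=\Psi(y)\Big[H(y)+O\big(t^{-1/2}(y^{-3}+y^3)\big)\Big]-\delta\big(\gamma+O(t^{-1})\big).\tag{16}$$

**Lemma 5.** Let $x\ge0$, $n\ge1$, $R\ge1$, and let $\varepsilon>0$ be small. Then:

(a) $\mathbb P_x(x_j\ge R\text{ for some }j<\tau_0)\le C(1+x)/R$;

(b) $\mathbb P_x(\tau_0>n)\le C(1+x)n^{-1/2}$;

(c) $\mathbb P_x(\tau_0>n,\ x_n\le n^\varepsilon)\le C_\varepsilon(1+x)n^{-3/2+6\varepsilon}$.

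*Proof.* We may assume that $n$ is large.

(a) The martingale $x_j+\psi_1(\omega_j)$, stopped at $\tau_0$, is bounded below by a constant. Apply the maximal inequality.

(b) Take $W=1-e^{-x/\sqrt n}$. By (15), $P\widetilde W\le\widetilde W-\frac D{2n}(1-W)$. On $x\ge-C_0$ we have $\widetilde W=W_++O(n^{-1/2})$. Optional stopping gives, for every $m$,
$$\mathbb E_x[W(x_m);\tau_0>m]+\frac D{2n}\sum_{j<m}\mathbb E_x[1-W(x_j);\tau_0>j]\le\frac{x+C}{\sqrt n}.$$
Both terms on the left are nonnegative. Writing $1=W+(1-W)$, we get $\sum_{j<n}\mathbb P_x(\tau_0>j)\le C(1+x)\sqrt n$, which implies (b).

(c) Take $\delta=0$, $\mu=1-\varepsilon$ and $\gamma=1-2\varepsilon$, so that $H\le-c_\varepsilon(y^{-2}+y^2)$. By (16), there is a constant $a$ such that, for large $t$ and $a-C_0\le x\le t^{2/3}$,
$$P\widetilde W_t\le\widetilde W_{t+1},\qquad \tfrac12W_t\le\widetilde W_t\le2W_t.$$
For $x>t^{2/3}$, all these functions are $O(e^{-ct^{1/3}})$.

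Put $t_0=n^{2\varepsilon}$. Up to negligible errors, $\widetilde W_{t_0+n-j}(X_j)$, for $j\le n$ and stopped at $\tau_a$, is a nonnegative supermartingale. Started from $x\ge a$, its initial value is at most $Cxn^{-\gamma-\mu/2}=Cxn^{-3/2+5\varepsilon/2}$. On the event $\{\tau_a>n,\ x_n\le a+n^\varepsilon\}$, its final value is at least $ct_0^{-3/2}=cn^{-3\varepsilon}$. Translating by $a$ proves (c). ∎

## 6. Convergence in Cases II and III

Write $X\prec Y$ if $|X|\le C_\varepsilon n^\varepsilon Y$ for every $\varepsilon>0$. We use the following form of optional stopping. If bounded functions $w_j$ satisfy $w_j\le Pw_{j+1}+\eta$ on a set $\mathcal O$ for $0\le j<n$, with $\eta\geq0$, then
$$w_0(X_0)\le\mathbb E\,w_\tau(X_\tau)+n\eta,\tag{17}$$
where $\tau$ is the smaller of $n$ and the exit time from $\mathcal O$.

In Case II we assume until Step 6 that $f_0$ is Gaussian, possibly degenerate.

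### Step 1. An upper bound

We claim that
$$\chi_n\prec n^{-\kappa}(1+x_+).\tag{18}$$
Let $\ell=n^\varepsilon$. By (10), all the $\chi_t$ are negligible on $x\le-\ell$. By (11) and (17), up to a negligible error,
$$|\chi_n|\le\mathbb E_x\big[|\chi_0(X_n)|;\tau_{-\ell}>n\big].$$
In Case II, apply Lemma 5(b). In Case III, $\chi_0$ is negligible on $x\ge\ell$, so Lemma 5(c) applies with $2\varepsilon$. As $\varepsilon$ is arbitrary, (18) follows.

### Step 2. Reduction to the Dirichlet heat equation

Let $\Gamma_j$ be the operator on $(0,\infty)$ with kernel $G_j(x-x')-G_j(x+x')$. We claim that, for integers $2m\le n\le m^2$ and $x\ge0$,
$$\chi_n-\Gamma_{n-m}\bar\chi_m\prec m^{-\kappa}(1+x/\sqrt n).\tag{19}$$

Let $g(x,\omega)=\operatorname{sgn}(x)\chi_m(|x|,\omega)$. This function is bounded, and $g\prec m^{-\kappa}(1+|x|)$. For $1\le j\le n$, restrict $g$ to $|x'-x|\le n^\varepsilon\sqrt j$. By (14), this changes $P^jg$ and $G_j*\bar g$ at $x$ negligibly. Lemma 4 therefore gives
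$$P^jg-G_j*\bar g\prec m^{-\kappa}(1+|x|/\sqrt j).\tag{20}$$
On $x\ge0$ we have $G_j*\bar g=\Gamma_j\bar\chi_m\prec m^{-\kappa}(1+x)$, because $\Gamma_j(1+x)\le1+x$.

Set $d_j=|\chi_{m+j}-P^jg|$ for $0\le j\le n-m$, and $\ell=n^\varepsilon$. Then:

* $d_0=0$ on $x>0$;
* $d_j\prec m^{-\kappa}\ell$ on $0\le x\le\ell$, by (18) and (20);
* $d_{j+1}\le Pd_j+Ce^{-\alpha\ell}$ on $x>\ell$, by (12).

The chain leaves $\{x>\ell\}$ through $[\ell-C_0,\ell]$. So (17), with $w_j=d_{n-m-j}$, gives $d_{n-m}\prec m^{-\kappa}\ell$ on $x\ge0$. Together with (20), this proves (19).

### Step 3. Linear behaviour near the wall

We show that there is a constant $c_*$ such that, for large real $t$,
$$|t^\kappa\chi_t-c_*x_+|\le Ct^{1/6}\qquad\text{for all }x\le3t^{1/5}.\tag{21}$$

We first treat integers $t=n$, on the larger range $x\le4n^{1/5}$. For $x\le0$, use (18). For $x\geq0$, take $m=\lfloor n^{9/10}\rfloor$ in (19). After multiplication by $n^\kappa$, the error in (19) is $\prec n^{3/20}$, hence $O(n^{1/6})$. It remains to evaluate $\Gamma_{n-m}\bar\chi_m$. The kernel of $\Gamma_j$ is always at most $Cxx'j^{-3/2}$, and for $x,x'\le\sqrt j$ it equals
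$$\frac{xx'}{\sqrt{4\pi}\,(Dj)^{3/2}}\Big(1+O\Big(\frac{x^2+x'^2}j\Big)\Big).\tag{22}$$

*Case III.* By (10), (11) and (14), $|\chi_m|\le Ce^{-c\min(x,x^2/m)}$ on $x\ge0$. So the region $x>m^{1/2+\varepsilon}$ contributes negligibly to
$$M_m=\int_0^\infty x\,\bar\chi_m(x)\,dx,$$
and (18) gives $\int_0^\infty x|\bar\chi_m|\,dx\prec1$.

The operators $\Gamma_j$ preserve the first moment. Integrating (19) against $x\,dx$, and discarding the negligible tails, gives $|M_{m'}-M_m|\le C_\varepsilon m^{-1/2+\varepsilon}$ whenever $2m\le m'\le4m$. Summing along dyadic scales shows that $M_m$ has a limit $M$, with
$$|M_m-M|\le C_\varepsilon m^{-1/2+\varepsilon}.\tag{23}$$
Now (22) gives $n^{3/2}\Gamma_{n-m}\bar\chi_m=x(c_*+O(n^{-1/20}))$, where $c_*=M/(\sqrt{4\pi}D^{3/2})$.

*Case II.* With $q$ as in §4, $|\chi_0-q|\le C\min(1,e^{-2x})$. Telescoping (12) and using (14), we see that $\bar\chi_m-\nu(q)$ is negligible on $x\ge m^{1/2+\varepsilon}$. It is bounded everywhere. Hence $\Gamma_{n-m}(\bar\chi_m-\nu(q))\prec(1+x)mn^{-3/2}$. Also $\Gamma_j1=x(\pi Dj)^{-1/2}(1+O(x^2/j))$. Therefore
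$$n^{1/2}\Gamma_{n-m}\bar\chi_m=c_*x+O\big((1+x)n^{-1/20}\big),\qquad c_*=\nu(q)/\sqrt{\pi D}>0.$$

Since $n^{1/5-1/20}\le n^{1/6}$, this proves the integer version of (21) in both cases.

Now let $t=n+r$ with $0\le r<1$. For $x\le n^{1/6}$, use $|\chi_t|\le P_r|\chi_n|$. For $n^{1/6}\le x\le3t^{1/5}$, use (12). In both ranges $P_rx_+=x_++O(1)$, and a step beyond $4n^{1/5}$ has negligible probability. This proves (21).

### Step 4. Positivity of $c_*$ in Case III

Replacing $\omega$ by $-\omega$ conjugates $\chi_n$, and $\nu$ is even. So $M_n$ is real. Since $\operatorname{Re}\chi_n\ge\chi_n^*$, we have
$$M_n\ge\int_0^\infty\!\!\int x\,\chi_n^*\,d\nu\,dx.$$
We show that the right side is at least $cn^{-1/5}$. By (23), this forces $M>0$.

Use the barrier with $\mu=1.1$ and $\gamma=1.2$. Now $H\ge0.1$, and $H\to\infty$ at $0$ and at $\infty$. So we can choose $0<\delta<\frac12\max\Psi$ so small that $\Psi H\ge2\gamma\delta$ on the compact interval $\mathcal I=\{\Psi\ge\delta/2\}$. For large $n$ and $y\in\mathcal I$, (16) gives
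$$P\widetilde W_n\ge\widetilde W_{n+1}+\tfrac12\gamma\delta\,n^{-\gamma-1}.$$

Put $g_n=(\widetilde W_n)_+1_{\{x/\sqrt{Dn}\in\mathcal I\}}$. For $y$ bounded away from $0$ we have $\widetilde W_n=n^{-\gamma}(\Psi-\delta+O(n^{-1/2}))$. Consequently, for large $n$, every point where $g_{n+1}>0$ satisfies $x/\sqrt{Dn}\in\mathcal I$. Moreover $g_n\ge\widetilde W_n$ at every point reachable from such a point in one step.

Suppose that $\chi_n^*\ge\eta g_n$ with $0<\eta\le1$. Where $g_{n+1}>0$, (13) gives
$$\chi^*_{n+1}\ge\eta\big(P\widetilde W_n-Ce^{-c\sqrt n}\big)\ge\eta g_{n+1},$$
provided $n\ge n_0$, with $n_0$ independent of $\eta$. Elsewhere the inequality $\chi^*_{n+1}\ge\eta g_{n+1}$ is trivial.

To start the induction, note that $|\varphi_0|<1$ almost everywhere, because $f_0$ is not a Dirac mass. By (5), Lemma 2 and the Markov property at time $n_0-\varepsilon_0$,
$$|\varphi_{n_0}(k)|\le\mathbb E_k|\varphi_0(\xi_{n_0})|<1\qquad(k\ne0).$$
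Thus $\chi^*_{n_0}$ is continuous and positive, and it dominates $\eta g_{n_0}$ for some $\eta>0$. Hence $\chi_n^*\ge\eta g_n$ for all $n\ge n_0$. Integrating gives $M_n\ge cn^{1-\gamma}=cn^{-1/5}$, as required.

### Step 5. Convergence and universality

Dilate so that $c_*=1$. Define
$$\chi^{(t)}_u(x,\omega)=t^\kappa\chi_u\big(x-\tfrac\kappa\alpha\log t,\omega\big),$$
which corresponds to the solution $u\mapsto\varphi_u(t^{\kappa/\alpha}k)$.

Take two normalised solutions and large times $t\le t'\le2t$. Put
$$n=\lfloor\sqrt t\rfloor,\qquad R=t^{1/5},\qquad\ell=t^{1/120},\qquad w_j=\big|\chi^{(t)}_{t-j}-\chi'^{(t')}_{t'-j}\big|\quad(0\le j\le n).$$
By (11), $w_j\le Pw_{j+1}$. By (21), both functions in the definition of $w_j$ equal $x_++O(t^{1/6})$ on $x\le2R$. Thus
$$w_j\le Ct^{1/6}\ \text{ on }x\le2R,\qquad w_j\le C\min(e^{\alpha x},t^\kappa)\ \text{ everywhere.}$$

Apply (17) on $\{-\ell<x<R\}$. Exits below $-\ell$ contribute negligibly. So do exits above $2R$, by the exponential moment of the increments. By Lemma 5(a) and (b), the remaining outcomes have probability at most $C(\ell+x_+)(R^{-1}+n^{-1/2})$. Since $\frac16-\frac15+\frac1{120}=-\frac1{40}$, we obtain
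$$w_0\le Ct^{-1/40}(1+x_+)\qquad(x\le t^{1/5}).$$
Summing over dyadic times shows that $\chi_t^{(t)}$ has a limit $\chi_\infty$, independent of the solution, with
$$|\chi_t^{(t)}-\chi_\infty|\le Ct^{-1/40}(1+x_+)\qquad(x\le t^{1/5}).\tag{24}$$
Taking $t=x^5$ in (24) and using (21) gives
$$\chi_\infty=x+O(x^{7/8})\qquad(x\to\infty).\tag{25}$$

### Step 6. General data in Case II

Let $f_0$ be any centred non-Dirac law of finite energy. Let $\chi'$ correspond to the Gaussian datum with the same covariance, and dilate both so that the Gaussian has $c_*=1$. By (11), $|\chi_r-\chi_r'|\to0$ as $x\to\infty$, uniformly in $r\in[0,1]$. So for each $\eta>0$ this difference is at most $\eta+C1_{\{x\le R_\eta\}}$ for some $R_\eta$.

Fix $x$ and $a>|x|$, and let $n=\lfloor t\rfloor$. By (10), (11) and (17),
$$|\chi_t^{(t)}-\chi_t'^{(t)}|\le Ce^{-2a}+t^{1/2}\eta\,\mathbb P_x(\tau_{-a}>n)+Ct^{1/2}\,\mathbb P_x\big(\tau_{-a}>n,\ x_n\le R_\eta+\tfrac14\log t\big).$$
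By Lemma 5(b) and (c), the upper limit as $t\to\infty$ is at most $Ce^{-2a}+C\eta(1+a)$. Let $\eta\to0$, and then $a\to\infty$. Thus $\chi_t^{(t)}\to\chi_\infty$ pointwise.

## 7. Proof of Theorem 1

In all three cases we have shown that, after a dilation depending on $f_0$,
$$\varphi_t(t^{\kappa/\alpha}k)\longrightarrow\Phi(k):=1-h(k)\chi_\infty(k).$$
By §4 and (25), $\Phi$ has the asymptotics stated in part 3. In particular it is continuous at $0$. Lévy's continuity theorem gives $\Phi=\hat F$ for a probability measure $F$, and proves part 1.

**Moments.** For $0<q<2$ we have $\int|v|^q\,dF=c_q\int\operatorname{Re}(1-\Phi)|k|^{-3-q}\,dk$. Also, $F$ has finite energy exactly when $\operatorname{Re}(1-\Phi)=O(|k|^2)$. This completes part 3.

**Evenness and absence of atoms.** Since $F$ is universal, we may take an isotropic Gaussian datum. By (5), $\varphi_t$ is then nonnegative and nonincreasing along rays. The same holds for $\Phi$, so $F$ is even.

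Let $m=\sup_\omega\lim_{r\to\infty}\Phi(r\omega)$. By part 3 and monotonicity, $m<1$. In (5) with $r=1$, keep only the first particle and one of its children, if it has any. This gives an upper bound. Pass to the rescaled limit $t\to\infty$, and then let $|k|\to\infty$ along rays. We get $m\le(1-\pi_1)m+\pi_1m^2$, where $\pi_1>0$ is the probability of a child by time 1. Hence $m=0$. The averages of $|\Phi|$ over large balls therefore tend to zero, and $F$ has no atoms.

**Stationarity.** For the Gaussian datum we have $|\chi_t^{(t)}|\le C(1+x_+)^8$ for large $t$. In Case I this follows from boundedness of $\chi_t$. Otherwise use (24) for $x\le t^{1/5}$, and the bound $Ct^\kappa$ for larger $x$. So the rescaled laws have uniformly bounded moments of each order $q<\alpha$.

The laws with Fourier transforms $\varphi_{t+r}(t^{\kappa/\alpha}k)$, $0\le r\le1$, solve (1) in the variable $r$, and each converges to $F$ as $t\to\infty$. For $\psi\in C_c^2$, the angular integral defining $\langle Q,\psi\rangle$ is continuous in $(v,v_*)$. It is bounded by
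$$C\int b\,\min(1,\theta^2|v-v_*|^2)\,d\sigma\le C_q|v-v_*|^q\qquad(2s<q<\alpha).$$
By uniform integrability we may pass to the limit in the weak form of (1). Undoing the normalisation $\beta=0$ gives part 2.

**Finite-energy profiles.** Suppose $f_t=\operatorname{Law}(e^{\beta't}V)$ is as in part 4. By part 1, $t^{\kappa/\alpha}e^{(\beta'-\beta)t}(V-\mathbb EV)$ converges in law to a nondegenerate dilate of $F$. This forces $\beta'=\beta$ and $\kappa=0$, and proves part 4. ∎

## 8. Proof of Theorem 2

We return to the original matrix, so $Bk=-Kk_1e_2$. In this section subscripts on $k$ denote coordinates.

**The energy exponent.** The collision part of $\mathcal L$ maps the quadratic form with matrix $N$ to the one with matrix $-\varrho(N-\frac13(\operatorname{tr}N)I)$. Let $\Lambda>0$ solve Truesdell's cubic
$$\Lambda(\Lambda+\varrho)^2=\tfrac23\varrho K^2,$$
and put $u=K/(\Lambda+\varrho)$. The form $g=|k|^2-2uk_1k_2+2u^2k_1^2$ is positive definite, and substitution gives $\mathcal Lg=\Lambda g$. So $\lambda(2)=\Lambda\sim(\frac23\varrho K^2)^{1/3}$.

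**An upper bound for $p<2$.** Let $2s<p<2$ and $0<\varepsilon\le1$. Put
$$g(k)=(k_1^2+\varepsilon^2k_2^2+k_3^2)^{p/2}.$$
Then $Bk\cdot\nabla g\le K\varepsilon g$ and $g(k^-)\le|k|^p\theta^p\le\varepsilon^{-p}\theta^pg(k)$.

If $p\le1$, subadditivity gives $g(k^+)-g(k)\le g(k^-)$. If $1<p<2$, then
$$g(k^+)-g(k)\le-\nabla g(k)\cdot k^-+Cg(k^-),$$
and the azimuthal mean of the linear term is $-p\sin^2\frac\theta2\,g(k)\le0$. In both cases $\mathcal Lg\le(K\varepsilon+C_p\varepsilon^{-p})g$. Choosing $\varepsilon=K^{-1/(p+1)}$ gives
$$\beta\le\lambda(p)/p\le C_pK^{p/(p+1)}.$$
Since $p/(p+1)<2/3$, we have $\beta<\lambda(2)/2$ for large $K$. This is Case III.

**The other cases.** By the pathwise construction in §2 and the perturbation series, $S_1$ depends strongly continuously on $A$. Testing it on the positive eigenfunction of a fixed matrix shows that $\lambda(p)$ is continuous in $A$. By convexity in $p$, so is $\lambda'(2)$. At $A=0$ we have $2\lambda'(2)-\lambda(2)=2\lambda_0'(2)<0$. So Case I holds for small $K$, and Case II holds for some $K$. This proves part 1.

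**Asymptotics with cutoff.** Let $\int b\,d\sigma=1$ and $0<p\le1$. Put $z=1+\lambda(p)$, which is positive by §3, and $J'g=\int b\,[g(k^+)+g(k^-)]\,d\sigma$. Duhamel's formula gives
$$h_p(k)=\int_0^\infty e^{-zt}(J'h_p)(e^{tB}k)\,dt.\tag{26}$$

First normalise so that $h_p\le|k|^p$, with equality at some unit vector. Evaluating (26) there and using Jensen's inequality gives
$$1\le2\int_0^\infty e^{-zt}(1+Kt)^p\,dt\le\frac2z\Big(1+\frac Kz\Big)^p.\tag{27}$$

Next normalise so that $h_p\ge|k_1|^p$, with equality at some unit vector, at which necessarily $k_1\ne0$. Then $J'h_p\ge m_p|k|^p$, where $m_p$ is the minimum of $J'|k_1|^p$ on the sphere. By Dini's theorem, $m_p\to2$ as $p\downarrow0$. At the point of equality, $|e^{tB}k|\ge|k_2-Ktk_1|=K|k_1||t-t_0|$ for some real $t_0$. So (26) gives
$$z^{1+p}\ge m_pK^p\inf_{t_0\in\mathbb R}\int_0^\infty e^{-t}|t-t_0|^p\,dt\ge(2-o(1))K^p,\tag{28}$$
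where $o(1)\to0$ as $p\to0$, uniformly in $K$.

Set $p=y/\log K$ with $y>0$ fixed. By (27) and (28),
$$\lambda(y/\log K)\longrightarrow2e^y-1\qquad(K\to\infty).$$
By convexity, the derivatives in $y$ converge too, and both convergences are locally uniform. The equation $\alpha\lambda'(\alpha)=\lambda(\alpha)$ therefore gives $\alpha\log K\to y_*$. Finally,
$$\frac{\beta}{\log K}\longrightarrow\frac{2e^{y_*}-1}{y_*}=2e^{y_*}.\qquad∎$$
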